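\documentclass[12pt,reqno]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\V}{\mathsf V}
\newcommand{\Hs}{\mathsf H}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Cal}{Cal}
\DeclareMathOperator{\interior}{int}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{constr}[thm]{Construction}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ques}[thm]{Question}
\newtheorem{fact}[thm]{Fact}

\title{Reeb flows with only hyperbolic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a smooth star-shaped hypersurface in $\R^4$ all of whose closed characteristics are hyperbolic. Thus a Reeb flow on the tight 3-sphere need not have an elliptic orbit. More generally, every cooriented contact structure on a closed 3-manifold has a smooth Reeb flow with only hyperbolic closed orbits, and the 2-sphere has a smooth area preserving diffeomorphism with only hyperbolic periodic points. The proof iterates a version of Zung's blowup of pseudo-Anosov dynamics. A construction with commutators of shears makes the limit $C^\infty$.
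\end{abstract}

\section{Introduction}

Smale asked whether every Kupka--Smale diffeomorphism of the 2-sphere has a sink or a source. Bowen and Franks found a $C^1$ counterexample \cite{BF}, and Franks and Young found a $C^2$ one \cite{FY}. The smooth case was settled by renormalization theory:

\begin{thm}[\cite{GST}]
There is a $C^\infty$ diffeomorphism of $S^2$ all of whose periodic points are hyperbolic saddles.
\end{thm}

In conservative dynamics, elliptic orbits take the place of sinks and sources. Recall that a closed orbit is \emph{hyperbolic} if its linearized return map has no eigenvalue on the unit circle. For a Reeb flow in dimension three, the only alternative is that both eigenvalues lie on the unit circle. We then call the orbit \emph{elliptic}, whether or not it is degenerate.

\begin{ques}\label{q:main}
Does every Reeb flow on the standard contact 3-sphere have an elliptic closed orbit? Equivalently, does every smooth compact star-shaped hypersurface in $\R^4$ have an elliptic closed characteristic?
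\end{ques}

This is the star-shaped form of Ekeland's problem for convex hypersurfaces. The known positive answers need extra hypotheses. They cover convex hypersurfaces which are pinched \cite{Ek}, centrally symmetric \cite{DDE}, or carry finitely many closed characteristics \cite{LZ}. In the symmetric case, dynamical convexity suffices \cite{AM}. There are also density results in low regularity topologies \cite{New,CO}. The possibility of a flow with no elliptic orbit has to be treated separately in work on generic Reeb dynamics \cite{CDHR}, and the companion problem of finding positive hyperbolic orbits has seen recent progress \cite{AS,Shi}. To our knowledge, Question~\ref{q:main} has remained open. We show that the answer is no.

\begin{mainthm}\label{thm:sphere}
There is a $C^\infty$ compact star-shaped hypersurface in $\R^4$ all of whose closed characteristics are hyperbolic.
\end{mainthm}

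In fact, no contact structure in dimension three forces an elliptic orbit.

\begin{mainthm}\label{thm:contact}
Every cooriented contact structure on a closed connected 3-manifold is defined by a $C^\infty$ contact form all of whose closed Reeb orbits are hyperbolic.
\end{mainthm}

Both theorems come from a construction on surfaces.

\begin{mainthm}\label{thm:surface}
Every orientation preserving mapping class of a closed oriented surface contains a $C^\infty$ area preserving diffeomorphism all of whose periodic points are hyperbolic. In particular, $S^2$ has such a diffeomorphism.
\end{mainthm}

\begin{rmk}
The closest earlier examples on $S^2$ that we know are Katok's Bernoulli diffeomorphisms \cite{Kat}, which retain finitely many degenerate periodic points. We make no claim that the hypersurface in Theorem~\ref{thm:sphere} is convex.
\end{rmk}

The starting point is an idea of Zung \cite{Zung}. He turns a transitive pseudo-Anosov flow into the Reeb flow of a stable Hamiltonian structure by blowing up finitely many orbits into solid tori, which he calls \emph{eyes}. A cone field keeps the dynamics outside the eyes hyperbolic. The eyes hold all the elliptic orbits, and they provide room to perform Dehn surgery and to adjust the cohomology class of the 2-form. We use eyes for the same purposes, with three changes:
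\begin{align*}
\text{eye bounded by a polygon} &\leadsto \text{eye bounded by a smooth circle}\\
\text{integrable flow in the eye} &\leadsto \text{another blown-up pseudo-Anosov flow}\\
\text{one generation of eyes} &\leadsto \text{infinitely many nested generations}
\end{align*}
The periods of the eyes grow from one generation to the next, so no closed orbit lies in eyes of every generation. Two difficulties have to be overcome:
\begin{enumerate}
\item The dynamics on the two sides of the boundary of an eye must match. We arrange this with an invariant quadratic form, as in the cone field arguments of \cite{Kat,Zung}. The blowup to a smooth circle is the one used in \cite{BT}.
\item The limit must be smooth. This is the main work of the paper.
\end{enumerate}
We do not use the results of \cite{Zung} which depend on symplectic field theory.

\subsection{Smoothness of the limit}

Here is an informal account of the second difficulty. An eye of period $q$ has area at most about $1/q$. Suppose we change its return map by a definite amount, spreading the change over $q$ round disks. The $C^r$ size of the change is then at least about $q^{(r-3)/2}$. So the direct approach, which is that of \cite{BF,FY}, stops short of $C^3$.

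However, a vertical shear $(x,y)\mapsto(x,y+\phi(x))$ becomes $C^r$ small when it is copied into a sufficiently long and thin rectangle. Turaev used this observation to realize arbitrary dynamics approximately, on a small part of phase space \cite{Tur}; see also \cite{BT,BGH}. We need an exact realization with no side effects elsewhere. We therefore use shears only inside commutators, and we find a family of commutators which reproduces itself: $m$ of them, placed in $m$ thin rectangles, can be written as a product of $c$ of them, where $c$ is independent of $m$. In this way infinitely many generations are encoded in finitely many smooth functions of one variable, up to a rapidly convergent correction.

The use of commutators to control supports is familiar from simplicity proofs for diffeomorphism groups \cite{Ban}. Our approximation scheme is in the spirit of the Solovay--Kitaev algorithm \cite{DN}.

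\section{Preliminaries}

All maps and forms are $C^\infty$, and diffeomorphisms preserve orientation. We write $[a,b]=aba^{-1}b^{-1}$. An area preserving diffeomorphism of a compact surface is \emph{good} if all its periodic points, including those on the boundary, are hyperbolic.

\subsection{Area preserving maps}

The Hamiltonian vector field of $h$ is defined by $\iota_{X_h}\omega=dh$, so $X_h=(h_y,-h_x)$ in the plane. We use the following standard facts; see \cite{Ban}.

A compactly supported area preserving diffeomorphism $g$ of an open disk is the time one map of a compactly supported Hamiltonian $h_t$. Its Calabi invariant is $\Cal(g)=\int_0^1\!\int h_t\,\omega\,dt$. This is a homomorphism, and conjugation by a map of constant Jacobian $d$ multiplies it by $d^2$.

By Moser's theorem, two closed disks of equal area are isomorphic. The isomorphism can be chosen to match given symplectic collar coordinates near the boundary. It can also match given finite families of disjoint symplectically embedded closed disks in the interior.

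The next lemma lets us spread a perturbation along an orbit of disks.

\begin{lem}\label{lem:spread}
Let $F$ be a diffeomorphism of a surface. Let $\alpha_1,\dots,\alpha_m$ be embeddings of a closed disk $Q$ with disjoint images, such that $F\alpha_i=\alpha_{i+1}$ for $i<m$. Let $h_1,\dots,h_m$ be diffeomorphisms supported in $\interior Q$, and put $W=\prod_i\alpha_ih_i\alpha_i^{-1}$. Then $WF$ is smoothly conjugate to $F\circ\alpha_m(h_m\cdots h_1)\alpha_m^{-1}$.
\end{lem}

\begin{proof}
The map $WF$ is conjugate to $FW$. Put $\Theta=\prod_{i\geq2}\alpha_i(h_{i-1}\cdots h_1)\alpha_i^{-1}$. Then $\Theta^{-1}FW\Theta=F$ on $\alpha_i(Q)$ for $i<m$. Every other point is sent by $FW\Theta$ outside $\bigcup_{i\geq2}\alpha_i(Q)$, where $\Theta^{-1}$ is the identity. The formula follows.
\end{proof}

\subsection{Pseudo-Anosov maps}

A \emph{flat surface} is a closed surface with finitely many cone points, and with charts on their complement whose transitions are $z\mapsto\pm z+\text{const}$. The cone angles are $k\pi$ with $k\geq1$. Marked points count as cone points. A \emph{pseudo-Anosov map} is an affine automorphism with hyperbolic derivative. After a linear change of the charts, its derivative is $\pm\operatorname{diag}(\Lambda,\Lambda^{-1})$ with $\Lambda>1$. The return map at a cone point rotates the horizontal prongs by an angle $j\pi$.

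\begin{fact}\label{fact:pa}
Every mapping class of a closed surface with finitely many marked points is represented by a pseudo-Anosov map, once we allow additional marked points.
\end{fact}

Indeed, we may assume that the punctured surface has negative Euler characteristic. Mark one more point. Its point pushing subgroup contains independent pseudo-Anosov classes \cite{Kra}. By the usual north--south argument, every coset of this subgroup contains a pseudo-Anosov class. Now apply \cite{Thu}.

\subsection{Open books}

A contact form is \emph{adapted} to an open book if its Reeb flow is positively transverse to the pages, and the binding, oriented as their boundary, consists of Reeb orbits. We use Giroux's theorem \cite{Gir}: every cooriented contact structure on a closed connected 3-manifold has a form adapted to an open book with connected binding, and forms adapted to the same open book define isotopic contact structures. The open book with disk pages gives the standard contact $S^3$.

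\section{Constructions}

\subsection{Blowup of cone points}

On a cone of angle $k\pi$, use the coordinates $\theta\in\R/k\pi\Z$ and $\rho=(x^2+y^2)/2$. The area form is $d\rho\wedge d\theta$. To \emph{blow up} the cone point is to replace it by the circle $\rho=0$.

Call a $\pi$-periodic function $a(\theta)$ \emph{admissible} if $h=\rho\,a(\theta)$ satisfies
\begin{equation}\label{eq:cone}
2h_{xy}>|h_{xx}+h_{yy}|\qquad\text{for }\rho>0.
\end{equation}
Since $h$ is homogeneous of degree two, the admissible functions form a $C^2$ open convex cone. This cone contains $\sin2\theta$, for which $h=xy$. It is preserved by $a\mapsto a^*$, where $a^*(\theta)=-a(-\theta)$.

The derivative of the quadratic form $q=dx^2-dy^2$ along any Hamiltonian flow is
\[
2h_{xy}(dx^2+dy^2)+2(h_{xx}+h_{yy})\,dx\,dy.
\]
So \eqref{eq:cone} says that the flow strictly increases $q$ on nonzero vectors.

The flow of $\rho\,a(\theta)$ is $\dot\theta=-a(\theta)$, $\dot\rho=\rho\,a'(\theta)$. It is smooth for all $\rho\in\R$. Let $\mathcal M(k,j,a)$ be its time one map followed by $\theta\mapsto\theta+j\pi$. A boundary circle of a surface diffeomorphism has \emph{type} $(k,j,a)$ if its first return map equals $\mathcal M(k,j,a)$ in some collar coordinates with $\rho\geq0$ and area form $d\rho\wedge d\theta$. Scaling the area form by a constant preserves the type. We call $(1,0,\sin2\theta)$ the \emph{standard} type.

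\begin{lem}\label{lem:blowup}
Let $A$ be a pseudo-Anosov map, and choose an admissible function $a$ for each orbit of cone points. The surface obtained by blowing up all cone points has a good diffeomorphism which agrees with $A$ outside small collars. The circle over a cone point with angle $k\pi$ and prong rotation $j\pi$ has type $(k,j,a)$.
\end{lem}

\begin{proof}
Consider an orbit of cone points of period $p$. Near each of its points, $A$ is the time one map of $\rho\,a_0$, where $a_0=(\log\Lambda)\sin2\theta$, followed by a rotation through a multiple of $\pi$. Replace this Hamiltonian by
\[
h=\rho\bigl((1-\chi)a_0+\chi\,a/p\bigr).
\]
Here $\chi=\chi(\log\rho)\in[0,1]$ equals $1$ near the cone point and vanishes outside a small neighbourhood. The terms of the Hessian of $h$ which involve derivatives of $\chi$ are $O(|\chi'|+|\chi''|)$. Hence \eqref{eq:cone} holds if $\chi$ varies slowly enough. The resulting map extends to the blowup and has the required types.

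At an interior periodic point, the linearized return map $L$ satisfies $q(Lv)>q(v)$ for $v\neq0$. No nonzero vector can be recurrent under $L$, so $L$ is hyperbolic. Near a periodic point on the boundary, the return map has the form $(\theta,\rho)\mapsto(g(\theta),\rho/g'(\theta))$. If $g'=1$ at that point, there would be a segment of interior periodic points of the same period. This contradicts their hyperbolicity.
\end{proof}

\begin{constr}[Gluing]\label{constr:glue}
Suppose $(\Sigma,f)$ has an orbit of $p$ boundary circles of type $(k,j,a)$, and $(\Sigma',f')$ has an invariant boundary circle of type $(k,-j,a^*)$. The map $(\theta,\rho)\mapsto(-\theta,-\rho)$ preserves area and con\-ju\-gates the two models. Use it to glue a copy of $\Sigma'$ to the first circle. Glue copies to the other $p-1$ circles, using the collars transported by $f$. Extend $f$ by the identity from each copy to the next, and by $f'$ from the last copy to the first.

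The result is smooth and area preserving, and it is good if $f$ and $f'$ are. We may first scale the area of $\Sigma'$ by any constant. Note that standard circles can be glued to each other.
\end{constr}

\begin{lem}\label{lem:holes}
For each $m=3^\ell$ with $\ell\geq1$, the disk with $m$ holes has a good diffeomorphism which permutes the holes cyclically, and for which every boundary circle is standard.
\end{lem}

\begin{proof}
The pillowcase $T^2/\pm1$ has four cone points of angle $\pi$. The matrix $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ fixes one and permutes the others cyclically. Lemma~\ref{lem:blowup} gives the case $m=3$. Gluing this example into the holes multiplies $m$ by three.
\end{proof}

\subsection{Approximation by commutators of shears}

For $\phi\in C_c^\infty(\R)$, define the shears with \emph{profile} $\phi$ by
\[
\V_\phi(x,y)=(x,y+\phi(x)),\qquad \Hs_\phi(x,y)=(x+\phi(y),y).
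\]
The commutator $[\V_\phi,\Hs_\psi]$ is compactly supported. Indeed, it fixes $(x,y)$ if $x$ is further than $\sup|\psi|$ from the support of $\phi$, and similarly for $y$. A \emph{brick} is a map
\[
\bigl[[\V_{\phi_1},\Hs_{\phi_2}],[\V_{\phi_3},\Hs_{\phi_4}]\bigr].
\]
It is a product of sixteen shears, its inverse is a brick, and its Calabi invariant is zero.

\begin{lem}\label{lem:approx}
Let $G_t$ be a smooth family of area preserving diffeomorphisms with $\Cal(G_t)=0$, where $t$ ranges over a compact interval. Suppose they are supported in a compact subset of a square $(-d,d)^2$. Fix an integer $\kappa\geq1$ and $\eta>0$. For all sufficiently large $M$ and all $t$, there is a product $p$ of at most $M$ bricks such that
\[
\|p^{-1}G_t-\id\|_{C^\kappa}\leq M^{-\kappa}.
\]
The bricks are supported in $(-d,d)^2$. Their profiles are supported in $(-d,d)$ and have $C^\kappa$ norm at most $\eta$.
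\end{lem}

\begin{proof}
Let $n$ be a large integer. In this proof, $O(\cdot)$ denotes a bound in every $C^r$ norm, with a constant which may depend on $r$ but not on $n$ or $t$.

\smallskip
\emph{Claim.} Let $\tau=n^{-b}$ with $b\geq1$. Suppose $g=\id+O(\tau)$ is area preserving, is supported in a fixed smaller square, and has $\Cal(g)=0$. Then there is a product $p$ of $n$ bricks, with profiles $O(\tau^{1/4})$, such that $p^{-1}g=\id+O(\tau^{5/4})$. The bricks can be supported in any prescribed slightly larger square, and the profiles in its side.
\smallskip

A generating function for $g$ gives $g=\id+\tau X_h+O(\tau^2)$, where $h=O(1)$ is supported in the smaller square. Since $\Cal(g)=0$, we have $\int h=O(\tau)$. After subtracting a multiple of a bump function, we may assume $\int h=0$. The Poincar\'e lemma then gives $h=u_x+v_y$ with $u,v=O(1)$ supported in that square. Let $\chi$ be a cutoff function equal to $1$ near its side. In terms of the Poisson bracket,
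\[
h=\{u,\ \chi(x)\,y\chi(y)\}+\{x\chi(x)\,\chi(y),\ v\}.
\]
Expand $u$ and $v$ in real Fourier series on $(-d,d)^2$ and multiply the series by $\chi(x)\chi(y)$. We obtain
\[
h=\sum_{\nu\geq1}c_\nu\,\{\phi^\nu_1(x)\phi^\nu_2(y),\ \phi^\nu_3(x)\phi^\nu_4(y)\}.
\]
Here $c_\nu$ decays faster than any power of $\nu$, while each $C^r$ norm of $\phi^\nu_i$ grows at most polynomially.

Taylor expansion in $s$ gives $[\V_{s\phi},\Hs_{s\psi}]=\id-s^2X_{\phi(x)\psi(y)}+O(s^3)$. Hence the brick with profiles $s\phi_1,\dots,s\phi_4$ equals
\[
\id\pm s^4X_{\{\phi_1\phi_2,\phi_3\phi_4\}}+O(s^5).
\]
The sign is universal. The constant in each $C^r$ bound is polynomial in finitely many norms of the profiles.

Apply this to the $\nu$th term with $s=|\tau c_\nu|^{1/4}$, changing the sign of one profile if necessary. Let $p$ be the product of the first $n$ of these bricks. By rapid decay, the remainders sum to $O(\tau^{5/4})$, and the cross terms in the composition are $O(\tau^2)$. The omitted terms are smaller than any power of $1/n$. So $p=\id+\tau X_h+O(\tau^{5/4})$, which proves the claim.

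Now choose isotopies $G^s$, $s\in[0,1]$, from $\id$ to $G=G_t$, with uniform bounds and support. Composing with the flow of a bump function, we may assume $\Cal(G^s)=0$. Put $g_i=G^{i/n}(G^{(i-1)/n})^{-1}=\id+O(1/n)$. Fix any $b$. A bounded number of applications of the claim gives $g_i=p_ie_i$, where $e_i=\id+O(n^{-b})$ and $p_i$ is a product of at most $Cn$ bricks.

Let $p=p_n\cdots p_1$. Then $p^{-1}G$ is a product of the $n$ conjugates $(G^{(i-1)/n})^{-1}e_iG^{(i-1)/n}$, so it equals $\id+O(n^{1-b})$. We have used at most $Cn^2$ bricks, with profiles $O(n^{-1/4})$. Take $b>2\kappa+1$ and $n=\lfloor\sqrt{M/C}\rfloor$.
\end{proof}

Let $J$ be the rotation of the plane through $\pi/2$.

\begin{lem}\label{lem:rotation}
On any given compact set, $J$ agrees with a product of bricks.
\end{lem}

\begin{proof}
The bricks with linear profiles generate a path connected subgroup of $SL_2(\R)$, hence a connected Lie subgroup. It is normalized by diagonal matrices, so its Lie algebra is a sum of weight spaces. Therefore it is either triangular or all of $SL_2(\R)$. The profiles with slopes $1,1,-1,-1$ give $\left(\begin{smallmatrix}19&6\\60&19\end{smallmatrix}\right)$, so it is not triangular. Write $J$ as a product of such bricks, and cut off their profiles outside a large interval.
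\end{proof}

\subsection{Words}\label{sec:words}

Let $I=[-1,1]$ and $S=I\times\R$. Fix a product of bricks $R$ such that
\begin{equation}\label{eq:R}
R(S)\subset\{|x|\leq7\},\qquad R(S)\cap\{|y|\leq7\}\subset\{x>3\}.
\end{equation}
To find one, take a profile $\psi$ with $\int\psi=0$, $|\psi|\leq5$, and $\psi=5$ on $[-8,8]$. Cut off the Hamiltonian of $\Hs_\psi$ for large $|x|$, and cancel the Calabi invariant far from $S$. Then approximate within distance $1/2$ using Lemma~\ref{lem:approx}.

Fix a closed round disk $Q$ about the origin whose interior contains $[-3,3]^2$ and the closed 1-neighbourhood of the support of $R$. Fix a product of bricks $P$ which equals $J$ on $Q$.

For a profile $\phi$ supported in $I$ with $|\phi|\leq1$, put
\[
K_\phi=[\V_\phi,R]=\V_\phi\circ R\V_\phi^{-1}R^{-1}.
\]
This map is supported in $\interior Q$, and also in $Z=S\cup R(S)$. It moves points by at most a constant times $\sup|\phi|$. By \eqref{eq:R}, we have $K_\phi^{\pm1}=\V_\phi^{\pm1}$ on $[-2,2]^2$.

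A \emph{letter} is a map $J^jK_\phi^{\pm1}J^{-j}$ with $j\in\{0,1,2,3\}$, so there are eight kinds of letter. A \emph{syllable} is a product of one letter of each kind, in a fixed order. Since $K_0=\id$, every letter can be written as a syllable.

A \emph{word} $w$ of length $N$ is a list of $8N$ profiles, specifying $N$ syllables. We write $\langle w\rangle$ for the composition of these syllables, so that concatenation satisfies $\langle ww'\rangle=\langle w\rangle\langle w'\rangle$. We write $\|w\|_r$ for the largest $C^r$ norm of a profile of $w$. Sums of words of equal length are taken profile by profile.

\begin{lem}\label{lem:letters}
There is $\eta\in(0,1)$ with the following property. Every brick whose profiles are supported in $I$ and bounded by $\eta$ is a product of sixteen letters. The profiles of these letters are those of the brick, up to signs and reflections.
\end{lem}

\begin{proof}
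For $j=0,1,2,3$, choose a letter $L_j=J^jK_{\psi_j}J^{-j}$ which agrees on $[-2,2]^2$ with $\V_{\phi_1}$, $\Hs_{\phi_2}$, $\V_{\phi_3}$, $\Hs_{\phi_4}$ respectively. We claim that the brick equals $T=[[L_0,L_1],[L_2,L_3]]$.

For small $\eta$, the two maps agree on $[-\frac32,\frac32]^2$, and the brick is the identity outside this square. By \eqref{eq:R}, we have $Z\cap JZ\cap J^2Z\cap J^3Z=I^2$. Moreover $Z\subset\{|x|\leq7\}$ and $JZ\subset\{|y|\leq7\}$. So there is $d>0$ such that every point $z\notin[-\frac32,\frac32]^2$ is at distance at least $d$ from some $J^jZ$. Take $\eta$ so small that sixteen letters move a point by less than $d$. Then we may delete $L_j$ when computing $T(z)$, which gives $T(z)=z$.
\end{proof}

\subsection{Compression}

Let $D$ be the closed disk of radius $1/2$ about the origin. Given numbers $\varepsilon,\delta>0$ and $x_1,\dots,x_m$, put
\[
\alpha_i(x,y)=(x_i+\varepsilon x,\ \delta y).
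\]
We call the sets $\alpha_i(Q)$ \emph{cells}. The next lemma is the reason that our limit will be smooth.

\begin{lem}\label{lem:compress}
There is an integer $c$ with the following property. For every $m$, there are $\varepsilon\in(0,\frac12)$ and $x_1,\dots,x_m$ such that for all $\delta\in(0,\varepsilon]$:
\begin{enumerate}
\item The cells are disjoint and lie in $\interior D$.
\item For any words $w^1,\dots,w^m$ of length $N$, with concatenation $w=w^m\cdots w^1$, there is a word $\Psi_\delta w$ of length $cN$ such that
\[
\langle\Psi_\delta w\rangle=\prod_{i=1}^m\alpha_i\langle w^i\rangle\alpha_i^{-1}.
\]
\item We have $\Psi_\delta w=\Psi_\delta0+\mathcal L_\delta w$, where $\mathcal L_\delta$ is linear. For every $r$,
\[
\|\mathcal L_\delta w\|_r\leq\delta\varepsilon^{-r}\|w\|_r,\qquad\|\Psi_\delta0\|_r\leq C(\delta,r),
\]
where $C(\delta,r)$ does not depend on $N$.
\end{enumerate}
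\end{lem}

\begin{proof}
Choose $\ell$ such that $Q\subset[-\ell,\ell]^2$, and such that the profiles of the bricks in $R$ and $P$ are supported in $[-\ell,\ell]$ and bounded by $\ell$. Choose $\varepsilon\leq\eta/\ell$ and the $x_i$ so that the intervals $x_i+[-10\varepsilon\ell,10\varepsilon\ell]$ are disjoint subsets of $[-\frac14,\frac14]$. This gives (1).

Write $\widehat g=\prod_i\alpha_ig\alpha_i^{-1}$. If $T$ is one of the bricks in $R$ or $P$, then $\widehat T$ is a \emph{single} brick. To obtain it, replace each vertical profile $\phi$ and each horizontal profile $\psi$ of $T$ by
\[
\sum_i\delta\,\phi\Bigl(\frac{x-x_i}\varepsilon\Bigr)\qquad\text{and}\qquad\varepsilon\,\psi\Bigl(\frac y\delta\Bigr)
\]
respectively. Indeed, the sixteen new shears move a point horizontally by at most $8\varepsilon\ell$ in total, so only one index $i$ affects a given point. By Lemma~\ref{lem:letters}, $\widehat R$ and $\widehat P$ are products of a number of letters which is independent of $m$, $\varepsilon$ and $\delta$.

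Now consider $m$ letters of the same kind, with profiles $\phi^1,\dots,\phi^m$. Put
\[
\Phi(x)=\sum_i\delta\,\phi^i\Bigl(\frac{x-x_i}\varepsilon\Bigr).
\]
On the $i$th cell, $\V_\Phi=\alpha_i\V_{\phi^i}\alpha_i^{-1}$. On the support of $\widehat R$, we have $\V_\Phi=K_\Phi$. Therefore
\[
\prod_i\alpha_iK_{\phi^i}\alpha_i^{-1}=[\V_\Phi,\widehat R]=[K_\Phi,\widehat R].
\]
Since $P=J$ on $Q$, it follows that
\begin{equation}\label{eq:parallel}
\prod_i\alpha_i\,J^jK_{\phi^i}^{\pm1}J^{-j}\,\alpha_i^{-1}=\widehat P^{\,j}\,[K_\Phi,\widehat R]^{\pm1}\,\widehat P^{-j}.
\end{equation}
The right side is a product of a bounded number of letters. Two of them have profile $\Phi$, and the others do not depend on the $\phi^i$. The summands of $\Phi$ have disjoint supports, so $\|\Phi\|_{C^r}\leq\delta\varepsilon^{-r}\max_i\|\phi^i\|_{C^r}$.

Apply \eqref{eq:parallel} at each of the $8N$ positions in the words $w^i$, and write each resulting letter as a syllable. This defines $\Psi_\delta w$ and proves (2) and (3).
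\end{proof}

\subsection{The main construction}

Fix a power of three $m\geq2c+16$, and then fix $\varepsilon$ and the $x_i$ as in Lemma~\ref{lem:compress}.

If $(r,\vartheta)$ are polar coordinates, then $(\theta,\rho)=(-\vartheta/2,\frac14-r^2)$ are collar coordinates for $D$. They extend over $Q\setminus D$ with $\rho<0$. Let $B_0$ be any area preserving diffeomorphism of $D$ which is the standard model near $\partial D$ in these coordinates. Let $b^t$ be a Hamiltonian flow supported in $\interior D$ with $\Cal(b^t)=t$, and put $B_t=B_0b^t$. We do not assume that $B_t$ is good.

\begin{prop}\label{prop:block}
For every sufficiently small $\delta$, there is a smooth family of area preserving diffeomorphisms $F_{\delta,t}$ of $D$, $t\in\R$, such that:
\begin{enumerate}
\item $F_{\delta,t}=B_0$ on a neighbourhood of $\partial D$ which is independent of $t$.
\item $F_{\delta,t}\,\alpha_i=\alpha_{i+1}$ on $Q$ for $i<m$, and $F_{\delta,t}\,\alpha_m=\alpha_1B_t$ on $D$.
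\item Every periodic point outside the \emph{eyes} $\alpha_i(D)$ is hyperbolic.
\item $\Cal(F_{\delta,t}B_s^{-1})=\gamma(\delta)+(\varepsilon\delta)^2t-s$ for a constant $\gamma(\delta)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take the disk with $m$ holes from Lemma~\ref{lem:holes}. Glue $(D,B_0)$ into the holes, with its area scaled by $\varepsilon\delta$. Scale the area of the holed disk so that the total area is that of $D$. Call the resulting diffeomorphism $F$.

For small $\delta$, the collar coordinates extend the inclusion of the first copy of $D$ to an embedding $\alpha_1'$ of $Q$, with Jacobian $\varepsilon\delta$. The embeddings $\alpha_i'=F^{i-1}\alpha_1'$, $1\leq i\leq m$, meet the holed disk in thin collars of distinct holes, so they have disjoint images. By Moser's theorem, we may identify the glued disk with $D$, matching the outer collars and taking $\alpha_i'$ to $\alpha_i$. This defines $F_{\delta,0}$.

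Put $F_{\delta,t}=F_{\delta,0}\circ\alpha_mb^t\alpha_m^{-1}$. Properties (1)--(3) hold by construction, and (4) follows from the scaling of $\Cal$.
\end{proof}

\section{Proof of Theorem~\ref{thm:surface}}

\subsection{Infinitely many generations of eyes}

\begin{prop}\label{prop:disk}
The disk has a good diffeomorphism with standard boundary.
\end{prop}

\begin{proof}
Fix a sequence $\delta_l\to0$, $l\geq1$, to which Proposition~\ref{prop:block} applies. We will use each $\delta_l$ for a long run of generations.

\smallskip
\emph{Step 1: Choice of constants.} Put $\gamma_l=\gamma(\delta_l)$ and $T_l=2(|\gamma_l|+|\gamma_{l+1}|+1)$. Let $\mathcal G_l$ be the family of maps
\[
F_{\delta_l,t}\,B_s^{-1},\qquad s=\gamma_l+(\varepsilon\delta_l)^2t,\qquad|t|\leq T_l+T_{l+1}.
\]
These have zero Calabi invariant and are supported in $\interior D$. Extend them to the plane by the identity.

To $G\in\mathcal G_l$ we associate the diffeomorphism $G^{-1}\alpha_1$ of the plane, where $\alpha_1$ is defined using $\delta_l$. Let $\beta$ be a composition of at most $n$ maps associated to $\mathcal G_1,\dots,\mathcal G_l$. By the chain rule, the derivatives of $\beta^{\pm1}$ of orders $1$ to $l+1$ grow at most exponentially in $n$. So there is a constant $A_l$ such that
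\begin{equation}\label{eq:conj}
\|\beta e\beta^{-1}-\id\|_{C^l}\leq A_l^n\,\|e-\id\|_{C^l}\qquad\text{whenever }\|e-\id\|_{C^l}\leq1.
\end{equation}
Choose an integer $\kappa_l\geq l$ with $2^{\kappa_l}\geq2A_l$. Then choose positive integers $n_1<n_2<\cdots$ such that:
\begin{enumerate}
\item[(a)] Lemma~\ref{lem:approx} applies to $\mathcal G_l$ for all $M\geq2^{n_l}$, with $d=1$, $\kappa=\kappa_l$, and the $\eta$ of Lemma~\ref{lem:letters}.
\item[(b)] $C(\delta_l,l)\leq2^{n_l}$.
\item[(c)] $2^{n_{l-1}-n_l}|\gamma_l|\leq2^{-l}$ for $l\geq2$.
\end{enumerate}
The generations are indexed by $n\geq n_1$. Write $l(n)=l$ when $n_l\leq n<n_{l+1}$. At generation $n$, the maps $\alpha_i$, $\Psi_n$ and $\mathcal L_n$ are those defined by $\delta_{l(n)}$.

Set
\[
t_n=\sum_{i\geq n}\gamma_{l(i)}\prod_{n\leq\nu<i}(\varepsilon\delta_{l(\nu)})^2.
\]
Each factor $(\varepsilon\delta_l)^2$ is less than $1/2$. So by (c) the series converges, and $|t_n|\leq T_{l(n)}$. We have $t_n=\gamma_{l(n)}+(\varepsilon\delta_{l(n)})^2t_{n+1}$. Hence, if we put
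\[
F_n=F_{\delta_{l(n)},\,t_{n+1}},\qquad G_n=F_nB_{t_n}^{-1},
\]
then $G_n\in\mathcal G_{l(n)}$.

Apply (a) with $M=2^n$, followed by Lemma~\ref{lem:letters}. We obtain a word $u_n$ and a map $e_n$ supported in $I^2$ with
\begin{equation}\label{eq:factor}
G_n=\langle u_n\rangle e_n,\qquad\|u_n\|_{l(n)}\leq1,\qquad\|e_n-\id\|_{C^{l(n)}}\leq2^{-n\kappa_{l(n)}}.
\end{equation}
The length of $u_n$ is at most $16\cdot2^n$. Pad it with zero profiles to length $(m-2c)2^n$.

\smallskip
\emph{Step 2: Convergence of the words.} We seek words $w_n$ of length $m2^n$ satisfying
\begin{equation}\label{eq:w}
w_n=(\Psi_nw_{n+1})\,u_n.
\end{equation}
The lengths agree, since $c2^{n+1}+(m-2c)2^n=m2^n$. Equation \eqref{eq:w} is an affine recursion $w_n=v_n+\mathcal L_nw_{n+1}$. Here $v_n=(\Psi_n0)u_n$, and the output of $\mathcal L_n$ is padded with zeros. We define
\[
w_n=\sum_{i\geq n}\mathcal L_n\cdots\mathcal L_{i-1}v_i.
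\]
Fix $r$. When $l(i)\geq r$, we have $\|v_i\|_r\leq2^i$ by (b) and \eqref{eq:factor}. The $i$th term then has norm at most
\[
2^i\prod_{n\leq\nu<i}\delta_{l(\nu)}\varepsilon^{-r}.
\]
This is summable because $\delta_l\to0$ while $\varepsilon$ is fixed. So the series converges in every $C^r$ norm. Each partial sum is obtained from a zero word by finitely many applications of \eqref{eq:w}, so its profiles are supported in $I$ and bounded by $1$. Thus $w_n$ is a word with smooth profiles, and \eqref{eq:w} holds.

\smallskip
\emph{Step 3: Convergence of the corrections.} Put $\beta_n=G_n^{-1}\alpha_1$, and define
\[
E_n=e_n\circ(\beta_ne_{n+1}\beta_n^{-1})\circ(\beta_n\beta_{n+1}e_{n+2}\beta_{n+1}^{-1}\beta_n^{-1})\circ\cdots.
\]
By \eqref{eq:conj} and \eqref{eq:factor}, the factor containing $e_i$ is within $2^{-i}$ of the identity in $C^{l(i)}$. So the product converges in $C^\infty$ to an area preserving diffeomorphism. It is supported in $I^2$, since $\beta_i(I^2)\subset D$. It satisfies
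\begin{equation}\label{eq:E}
E_n=e_n\circ G_n^{-1}\,\alpha_1E_{n+1}\alpha_1^{-1}\,G_n.
\end{equation}

\smallskip
\emph{Step 4: The periodic points.} Let $g_n=\langle w_n\rangle E_n$. This is a smooth area preserving diffeomorphism. Combining \eqref{eq:factor}, \eqref{eq:w} and \eqref{eq:E} gives
\[
g_n=\langle\Psi_nw_{n+1}\rangle\circ\alpha_1E_{n+1}\alpha_1^{-1}\circ G_n.
\]
Split $w_{n+1}=w^m\cdots w^1$ into words of equal length. Put $h_1=\langle w^1\rangle E_{n+1}$, and $h_i=\langle w^i\rangle$ for $i\geq2$. By Lemma~\ref{lem:compress},
\[
g_n=W_nG_n,\qquad W_n=\prod_i\alpha_ih_i\alpha_i^{-1},\qquad h_m\cdots h_1=g_{n+1}.
\]
In particular, every $g_n$ is supported in $\interior D$.

Consider the diffeomorphism $f_n=g_nB_{t_n}=W_nF_n$ of $D$. It has standard boundary. By Lemma~\ref{lem:spread}, it is smoothly conjugate to
\[
F_n\circ\alpha_m\,g_{n+1}\,\alpha_m^{-1}.
\]
This map agrees with $F_n$ outside the eyes and permutes the eyes cyclically. In the chart $\alpha_1$, its return map to the first eye is $B_{t_{n+1}}g_{n+1}$, which is conjugate to $f_{n+1}$.

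Suppose $f_n$ has a non-hyperbolic periodic point of period $p$. By Proposition~\ref{prop:block}(3), the corresponding orbit lies in the eyes. So $m$ divides $p$, and $f_{n+1}$ has a non-hyperbolic periodic point of period $p/m$. This cannot continue indefinitely. Hence every $f_n$ is good.
\end{proof}

\subsection{Eyes of arbitrary type}

\begin{prop}\label{prop:fill}
Let $k\geq1$, let $j\in\Z$, and let $a$ be admissible. There is a good diffeomorphism of the disk with boundary type $(k,j,a)$. There is also a good diffeomorphism of the annulus with one invariant boundary circle of type $(k,j,a)$ and one of standard type.
\end{prop}

\begin{proof}
Take a convex lattice polygon with $k+2$ sides, and fold each side onto itself at its midpoint. The result is a flat sphere with one cone point of angle $k\pi$ and $k+2$ further cone points of angle $\pi$. It is a branched cover of the pillowcase, so it decomposes into horizontal cylinders with rational moduli, and likewise into vertical ones. Twisting in these cylinders gives affine maps with derivatives $\left(\begin{smallmatrix}1&n\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\-n&1\end{smallmatrix}\right)$ for some $n\geq3$. They fix all horizontal and all vertical prongs respectively. Their product $A$ fixes every cone point and has trace $2-n^2<-2$, so it is pseudo-Anosov.

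At the first cone point, each twist changes $\theta$ by an amount in $(-\pi,0]$. So $A$ moves an eigendirection by an amount in $(-2\pi,0]$. This amount is an odd multiple of $\pi$, because the eigenvalues are negative. Therefore it is $-\pi$, and a positive power of $A$ has prong rotation $j\pi$ modulo $k\pi$.

Apply Lemma~\ref{lem:blowup} to this power, using $a$ at the first cone point and $\sin2\theta$ at the others. Glue the disk of Proposition~\ref{prop:disk} to all, or all but one, of the other $k+2$ circles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
Represent the mapping class by a pseudo-Anosov map with marked points, using Fact~\ref{fact:pa}. Blow it up by Lemma~\ref{lem:blowup}. Fill each orbit of boundary circles with good disks, using Proposition~\ref{prop:fill} and Construction~\ref{constr:glue}. These changes take place in disks, so they preserve the mapping class on the closed surface.
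\end{proof}

We will also need to control twisting along a boundary circle. Consider an annulus map with fixed points on both boundary circles. Its \emph{twist} is the difference between the translation numbers of a lift along the two boundary lines.

\begin{lem}\label{lem:twist}
Every nonzero integer is the twist of a good annulus map with two standard boundary circles.
\end{lem}

\begin{proof}
For $n\neq0$, consider the maps $(x,y)\mapsto(x+2ny,y)$ and $(x,y)\mapsto(x,y+2nx)$ of the pillowcase. Blow up the cone points $(0,0)$ and $(0,\frac12)$ to get an annulus. The first map is an $n$-fold Dehn twist along the core $y=\frac14$, so its twist is $n$, with a suitable sign convention. The second map fixes the arc $x=0$ pointwise, so its twist is zero.

On each boundary circle, both maps send the interval of directions $nxy\geq0$ into itself. So their lifts with fixed points compose to a lift with a fixed point, and the product has twist $n$. The product has trace $2+4n^2$, so it is pseudo-Anosov. Apply Lemma~\ref{lem:blowup} with $a=\sin2\theta$, which does not change the twist. Fill the other two circles using Proposition~\ref{prop:disk}.
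\end{proof}

\section{Contact forms}

As in \cite{Zung}, we pass from a mapping torus to a closed manifold by a Dehn filling inside an eye. The solid torus we attach must itself have only hyperbolic orbits.

\subsection{The binding}

Let $\DD$ be the round disk of area one. Use the polar angle $\vartheta\in\R/\Z$ and the coordinate $u=1-\pi r^2$, so that the area form is $d((1-u)\,d\vartheta)$. Put $v(\vartheta)=-\sin2\pi\vartheta$. In the collar coordinates $(\theta,\rho)=(-\pi\vartheta,u/\pi)$, we have $u\,v(\vartheta)=\rho\,\pi\sin2\theta$.

By Proposition~\ref{prop:fill}, there is a 1-periodic Hamiltonian $H_t$ on $\DD$ which equals $u\,v(\vartheta)$ near the boundary, and whose time one map is good. On $U_1=\DD\times\R/\Z$, put
\[
\lambda_1=(1-u)\,d\vartheta+(N+\sigma+H_t)\,dt,
\]
where $\sigma>0$ will be small. Fix an integer $N\geq2$ so large that:
\begin{enumerate}
\item $\lambda_1$ is contact for all $\sigma\geq0$, and remains so when $H$ is replaced by $\tau H$, $\tau\in[0,1]$.
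\item The function $a_N(\theta)=\pi\sin2\theta/(N-\sin2\theta)$ is admissible.
\end{enumerate}
The second condition can be met because $Na_N\to\pi\sin2\theta$ in $C^2$. The Reeb flow of $\lambda_1$ is a reparametrization of the flow of $\partial_t+X_{H_t}$, so its closed orbits are hyperbolic.

Near $\partial U_1$, change coordinates to $(t,u',s)$, where
\[
s=\vartheta+Nt,\qquad u'=-u\,(N+v(\vartheta))/\sigma.
\]
Then $\lambda_1=(1-u)\,ds+(\sigma+u(N+v))\,dt$, which we rewrite as
\begin{equation}\label{eq:binding}
\lambda_1=ds+\sigma\zeta_0,\qquad\zeta_0=(1-u')\,dt+\frac{u'}{N+v(s-Nt)}\,ds.
\end{equation}
The form $\zeta_0$ does not depend on $\sigma$. It makes sense for $u'\geq0$, on the other side of $\partial U_1$.

Let us compute the return map of $\ker d\zeta_0$ to $\{s=0\}$. It preserves area and is linear in $u'$, so it is determined by its action on the circle $u'=0$. There we have $dt/ds=1/(N+v)$, and hence $d\vartheta/ds=v/(N+v)$. This says that $\pi\vartheta$ follows the vector field $-a_N$. Use the collar coordinates $(\theta,\rho)=(-N\pi t,\,u'/N\pi)$. Since $\theta=\pi\vartheta-\pi s$, the return map is $\mathcal M(N,-1,a_N)$.

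\subsection{The pages}

Let $\Sigma$ be a compact surface with connected boundary and area one. Let $f$ be a good diffeomorphism of $\Sigma$ with boundary type $(N,-1,a_N)$. Its mapping torus $U_2$ has a fibration $s:U_2\to\R/\Z$, and the area form of $\Sigma$ induces a closed 2-form $\Omega$ on $U_2$. By the computation above, there are coordinates $(t,u',s)$ near $\partial U_2$ in which $\Omega=d\zeta_0$.

Glue $U_2$ to $U_1$ using these coordinates, and call the result $M_f$. The function $s$ extends to an open book on $M_f$ whose binding is the core of $U_1$.

The binding is null-homologous, so each class in $H^1(M_f;\R)$ is represented by a closed form $\mu$ supported in $\interior U_2$. Define $o(f)\in H_1(M_f;\R)$ by
\[
\langle\mu,o(f)\rangle=\int_{U_2}\mu\wedge\Omega.
\]
This is well defined because $\Omega$ vanishes on $\partial U_2$.

\begin{lem}\label{lem:contact}
If $o(f)=0$, then the contact structure supported by this open book has a contact form with only hyperbolic closed Reeb orbits.
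\end{lem}

\begin{proof}
Extend $\zeta_0$ to any 1-form $\zeta'$ on $U_2$. The closed form $\Omega-d\zeta'$ is supported in the interior. Its pairing with $ds$ is $\operatorname{area}(\Sigma)-\int_{\partial\Sigma}\zeta_0=0$. Its pairing with each form $\mu$ as above is $\langle\mu,o(f)\rangle=0$. These classes span $H^1(U_2;\R)$. By Poincar\'e duality, $\Omega$ has a primitive $\zeta$ equal to $\zeta_0$ near the boundary.

For small $\sigma$, the form $\lambda_2=ds+\sigma\zeta$ is contact, and its Reeb flow is a reparametrized suspension of $f$. By \eqref{eq:binding}, $\lambda_1$ and $\lambda_2$ glue to a smooth contact form. All its closed orbits are hyperbolic.

It remains to identify the contact structure. For $\tau\in[0,1]$, replace $v$ by $\tau v$ and $H$ by $\tau H$ throughout. This changes only the $ds$ coefficient of $\zeta_0$, and we extend the change to $\zeta$ with a cutoff function. For small $\sigma$ we obtain a smooth family of closed contact manifolds. Throughout the family, the Reeb flow is positively transverse to the fibers of $U_2$. At $\tau=0$, the Reeb field on $U_1$ is a positive multiple of $\partial_t$, and $ds(\partial_t)=N>0$. So this form is adapted to the open book. Gray stability completes the proof.
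\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Let $f$ be a good diffeomorphism of the disk with boundary type $(N,-1,a_N)$, as given by Proposition~\ref{prop:fill}. The open book has disk pages, so $M_f=S^3$ and $o(f)=0$. Lemma~\ref{lem:contact} gives a contact form for the standard contact structure with only hyperbolic orbits. After a diffeomorphism, it equals $g\,\lambda_{\mathrm{std}}$ for a positive function $g$ on $S^3$. The required hypersurface is $\{\sqrt{g(z)}\,z\mid z\in S^3\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:contact}]
Choose an open book with connected binding supporting $(M,\xi)$. Sections of its fibration represent every class in $H_1(M;\Z)$. So we can isotope the monodromy to fix points $z_1,\dots,z_d$ whose suspensions $\Gamma_1,\dots,\Gamma_d$ generate $H_1(M;\R)$ as a convex cone.

Collapse the boundary of the page to a point $z_\infty$, and mark $z_1,\dots,z_d,z_\infty$. Apply Fact~\ref{fact:pa} and Lemma~\ref{lem:blowup}. Fill all boundary circles with good disks, except for the circle over $z_\infty$. To that circle, attach two annuli from Proposition~\ref{prop:fill}. The first changes the boundary type to the standard one, and the second changes it to $(N,-1,a_N)$.

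We now have a good diffeomorphism $f$ of the page. The monodromy of $M_f$ differs from the given one by a power of the boundary Dehn twist. If this power is nonzero, cancel it by inserting an annulus from Lemma~\ref{lem:twist} between the two annuli. Then $M_f$ is $M$ with the given open book.

Finally, we adjust $o(f)$ by scaling the eyes, as in \cite{Zung}. Construction~\ref{constr:glue} lets us give the disk at $z_i$ any area $A_i>0$. We may compute $o(f)$ using forms $\mu$ which are constant multiples of $ds$ near the suspensions of these disks. Before the total area is normalized, we find
\[
o(f)=o_0+\sum_iA_i[\Gamma_i],
\]
where $o_0$ does not depend on the $A_i$. Since the $[\Gamma_i]$ generate $H_1(M;\R)$ as a convex cone, this vanishes for some positive $A_i$. Normalize the total area to one and apply Lemma~\ref{lem:contact}.
\end{proof}

\section{Questions}

\begin{ques}
Can the hypersurface in Theorem~\ref{thm:sphere} be dynamically convex, or even convex?
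\end{ques}

\begin{ques}
Is there a Riemannian or Finsler metric on $S^2$ all of whose closed geodesics are hyperbolic?
\end{ques}

Our construction relies on cutoff functions, and the boundary of each eye is an invariant circle made of saddle connections. This suggests one more problem.

\begin{ques}
Can a good diffeomorphism of $S^2$ be real analytic, or topologically transitive?
\end{ques}

\end{document}
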